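# Random colourings and infinite motion: soluble stabilisers and a sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a locally compact permutation group with infinite motion on a countable set. Colour each point $1$ with probability $p$ and $0$ otherwise, independently. We prove that the stabiliser of the colouring is almost surely compact and soluble, with derived length bounded in terms of $p$ alone. For $2$-closed groups, and for locally finite graphs, the stabiliser is almost surely trivial when $p^2+(1-p)^2\le 1/\sqrt2$, and this range is best possible. The case $p=1/2$ proves Lehner's random colouring conjecture of 2013. The proofs do not use the classification of finite simple groups, and they remove it from the existence theorems of Babai and Lehner.

## 1. Introduction

Let $X$ be countably infinite and let $G\le \operatorname{Sym}(X)$. A *colouring* is a map $c\colon X\to\{0,1\}$. It is *asymmetric* if its stabiliser $G_c$ is trivial. For $0<p<1$, the *$p$-random colouring* has independent values with $\mathbb P(c(x)=1)=p$.

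The group $G$ has *infinite motion* if every non-identity element moves infinitely many points. In the topology of pointwise convergence, $G$ is *compact* if and only if it is closed and has only finite orbits. It is *locally compact* if and only if it is closed and the pointwise stabiliser of some finite set is compact. It is *$2$-closed* if it contains every permutation that preserves each $G$-orbit on $X\times X$. The automorphism group of a connected locally finite graph is $2$-closed and locally compact.

### Previous results

Babai [3] proved Tucker's conjecture that every connected locally finite graph with infinite motion has an asymmetric colouring. Lehner [9] extended this to all locally compact groups with infinite motion, confirming a conjecture of Imrich, Smith, Tucker and Watkins [7]. Lei, Wang and Zhao [10] recently obtained a list version, with continuum many inequivalent colourings.

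All three results depend on the classification of finite simple groups (CFSG), and Babai raised the question of avoiding it. Sabatini [13] has related classification-free results on set stabilisers in finite groups.

These theorems construct special colourings. Lehner [8] conjectured that, for a locally finite graph with infinite motion, the $\frac12$-random colouring is almost surely asymmetric. He verified this for countable automorphism groups and for several classes of graphs. For closed subdegree-finite groups with infinite motion, he showed that the stabiliser is almost surely nowhere dense and Haar null. To my knowledge, this was the best general result on random colourings.

### New results

**Theorem A.** *For each $p\in(0,1)$ there is an integer $d(p)$ such that the following hold for every locally compact $G\le\operatorname{Sym}(X)$ with infinite motion.*

*(a) The stabiliser of the $p$-random colouring is almost surely compact and soluble of derived length at most $d(p)$.*

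*(b) The asymmetric colourings form a comeagre subset of $\{0,1\}^X$.*

In (a), "soluble" cannot be replaced by "finite" or by "nilpotent", for any $p$ (Section 7). Part (b) contains the existence theorems of Babai and Lehner. We deduce it from (a), and its novelty is that the proof avoids CFSG.

**Theorem B.** *For $p\in(0,1)$ the following are equivalent.*

*(i) $p^2+(1-p)^2\le 1/\sqrt2$. That is, $p_*\le p\le 1-p_*$, where $p_*=\frac12\bigl(1-\sqrt{\sqrt2-1}\bigr)=0.1782\ldots$*

*(ii) For every $2$-closed locally compact group with infinite motion, the $p$-random colouring is almost surely asymmetric.*

*(iii) For every countable locally finite graph with infinite motion, the $p$-random colouring is almost surely asymmetric.*

*Moreover, there is a connected vertex-transitive $6$-regular graph with infinite motion whose $p$-random colouring is almost surely not asymmetric whenever (i) fails.*

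Thus Lehner's conjecture is true. The proof of Theorem B also avoids CFSG.

From Babai [3] we take the scheme of shrinking a fixed finite quotient by colouring successive finite sets, treating insoluble quotients first. From Lehner [9] we take the reduction from locally compact to compact groups. The main new ingredients are two probability bounds that are uniform over finite permutation groups (Sections 3 and 4), and a branching argument (Section 6).

## 2. Preliminaries

Fix $p$, and put $q=1-p$ and $\rho=\max(p,q)$. Unless stated otherwise, $c$ is the $p$-random colouring of the set under discussion.

We write $G_B$ and $G_{(B)}$ for setwise and pointwise stabilisers, $G|B$ for the group induced on an invariant set, and $G^{(i)}$ for the terms of the derived series. A *section* is a quotient of a subgroup. Singletons and the whole domain count as blocks of a transitive group.

If $L$ is compact and $F$ is finite and invariant, then $L_c|F$ is the eventual value of $L_{c|W}|F$ as the finite invariant set $W$ increases to $X$. It is therefore a Borel function of $c$. This observation settles the measurability questions below.

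The *weight* of a finite set $B$ is $w(B)=\sum_{x\in B}c(x)$. We use three elementary facts.

**(W1)** If $B\ne B'$, then $\mathbb P(w(B)=w(B'))\le\rho$. If $B\neq\emptyset$, each parity of $w(B)$ has probability in $[1-\rho,\rho]$. Both follow by conditioning on all colours but one.

**(W2)** $\max_k\mathbb P(w(B)=k)\to0$ as $|B|\to\infty$.

**(W3)** Suppose that points receive independent labels, and each label takes any given value with probability at most $\alpha$. A permutation moving $m$ points preserves the labels with probability at most $\alpha^{m/2}$. Indeed, the labels on a cycle of length $r\ge2$ agree with probability at most $\alpha^{r-1}\le\alpha^{r/2}$.

We also use the following classical results, all proved without CFSG.

**(F1)** Primitive groups of degree $n$ not containing $A_n$ have order $e^{o(n)}$ (Babai [1, 2]; see also Pyber [12]).

**(F2)** A soluble permutation group of degree $m$ has order at most $24^{(m-1)/3}<3^m$ (Dixon [5]).

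**(F3)** A finite primitive group is of one of three kinds [6, Chapter 4]:

- a subgroup of $\mathrm{AGL}(k,r)$, with $r$ prime, in its natural action;
- a group with a unique minimal normal subgroup, which is nonabelian;
- a group with exactly two minimal normal subgroups, which are nonabelian, are regular, and centralise each other.

Soluble primitive groups are of the first kind, so their non-identity elements move at least half of the points.

**(F4)** For permutations $g,h$ of a finite set, $|\operatorname{supp}[g,h]|\le3\,|\operatorname{supp}g\cap\operatorname{supp}h|$ (Bochert's commutator estimate; see [6]).

## 3. Insoluble quotients

Call a finite group *monolithic* if it has a unique minimal normal subgroup and this subgroup is nonabelian. Every insoluble finite group has a monolithic section.

**Lemma 1.** *Some subset of $\mathbb F_r^k$ has soluble stabiliser in $\mathrm{AGL}(k,r)$.*

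*Proof.* We may assume $k\ge2$. Take a complete flag of subspaces $V_0<\dots<V_k$, and put $S_0=V_0$ and $S_i=V_i\setminus S_{i-1}$.

For $i\ge2$, the set $S_i=(V_i\setminus V_{i-1})\cup S_{i-2}$ contains more than half of $V_i$, so its affine span is $V_i$. An affine map preserving $S_i$ therefore preserves $V_i$ and $S_{i-1}$.

Hence the stabiliser of $S_k$ preserves $V_k,\dots,V_2$ and $S_1$. If $r>2$, it also preserves $V_1$, the affine span of $S_1$. Its linear parts are thus triangular, apart from one $\mathrm{GL}(2,2)$ block when $r=2$. So it is soluble. ∎

**Proposition 2.** *There are $k_0\in\mathbb N$ and $\varepsilon>0$, depending only on $p$, with the following property. Let $H\le\operatorname{Sym}(U)$ with $U$ finite, and let $\varphi\colon H\to Q$ be an epimorphism onto a monolithic group. Suppose that $|Q|>k_0$, or that $H$ has no monolithic section of order greater than $|Q|$. Then*
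$$\mathbb P\bigl(\varphi(H_c)=Q\bigr)\le1-\varepsilon .$$

*Proof.* By (F1), choose $n_0\geq 1$ such that $|P|\rho^{n/6}\le\frac12$ for every primitive group $P$ of degree $n>n_0$ not containing $A_n$. Put $k_0=n_0!$ and $\varepsilon=(1-\rho)^{n_0}$. Then $\varepsilon\le1-\rho\le\frac12$.

Let $M$ be the minimal normal subgroup of $Q$. We use two observations.

- If $K\trianglelefteq J\le H$ and $\varphi(J)=Q$, then $\varphi(K)=1$ or $\varphi(K)\ge M$.
- If subgroups $K_1,\dots,K_l$ normalise each other and all their images contain $M$, then $\varphi(\bigcap K_i)\ge M$. This follows by induction from $[K_1,K_2]\le K_1\cap K_2$ and $[M,M]=M$.

**Step 1: transitivity.** The kernels of $H$ on its orbits intersect trivially. By the observations, one of them lies in $\ker\varphi$. Passing to the group induced on that orbit preserves the hypotheses, so we may assume that $H$ is transitive.

Put $N=\ker\varphi$. If $\varphi(H_c)=Q$, then $H_c$ permutes the $N$-orbits transitively, so they all have the same weight. If $N$ is intransitive, this has probability at most $\rho$, and we are done. So assume that $N$ is transitive. Then $\varphi(H_x)=Q$ for each point $x$, and hence $\varphi(H_B)=Q$ for each block $B$.

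**Step 2: a primitive section.** Choose a minimal block $B$ with $\varphi(H_{(B)})=1$. The block $U$ has this property, and singletons do not. Let $B_1,\dots,B_n$ be the $H_B$-translates of a maximal block properly contained in $B$. Then $H_B$ acts primitively on $\{B_1,\dots,B_n\}$. Let $K$ be the kernel of this action, and put $P=H_B/K$.

We claim that $\varphi(K)=1$. Otherwise $\varphi(K)\ge M$. By minimality of $B$, also $\varphi(H_{(B_i)})\ge M$. Both $K$ and $H_{(B_i)}$ are normal in $H_{B_i}$, so $\varphi(K_{(B_i)})\ge M$. The groups $K_{(B_i)}$ are normal in $K$ and intersect in $H_{(B)}$. Thus $\varphi(H_{(B)})\ge M$, a contradiction.

So $\varphi$ induces an epimorphism $\psi\colon P\to Q$. Its kernel $N_0=N_B/K$ is transitive, and in particular nontrivial. Proper quotients of $A_n$ and $S_n$ are soluble, so $P$ does not contain $A_n$.

**Step 3: colouring the section.** Let $\bar c(B_i)$ be the parity of $w(B_i)$. We show that
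$$\mathbb P\bigl(\psi(P_{\bar c})\ne Q\bigr)\ge\varepsilon. \tag{1}$$

Suppose first that $n>n_0$. Let $g\in P\setminus N_0$ have support of least size $m$. The normal closure of $\psi(g)$ is nonabelian, so $g$ has a conjugate $g'$ with $[g,g']\notin N_0$.

Averaging over the transitive group $N_0$ gives an $N_0$-conjugate $h$ of $g'$ with $|\operatorname{supp}g\cap\operatorname{supp}h|\le m^2/n$. Since $[g,h]\notin N_0$, (F4) gives $m\le3m^2/n$, that is, $m\ge n/3$. By (W1) and (W3), the probability that some element outside $N_0$ preserves $\bar c$ is at most $|P|\rho^{n/6}\le\frac12$. This gives (1).

Now suppose that $n\le n_0$. Every value of $\bar c$ has probability at least $\varepsilon$, so it suffices to find one subset $S$ with $\psi(P_S)\ne Q$. Since $|Q|<|P|\le k_0$, the second hypothesis applies, and $P$ is not monolithic. If $P$ is affine, use Lemma 1.

Otherwise $P$ has two minimal normal subgroups $M_1,M_2$, say with $M_1\le N_0$. Since $C_P(M_2)=M_1$, the group $P/M_1$ is monolithic. The hypothesis therefore forces $N_0=M_1$.

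Identify the domain with $M_1$, so that $M_1$ and $M_2$ act by left and right multiplications. Take $1\ne t\in M_1$. As $M_1$ is perfect with trivial centre, $t$ has a conjugate $t'\notin\{t,t^{-1}\}$ in $M_1$. The sets $S=\{1,t\}$ and $\{1,t'\}$ lie in the same $P$-orbit but in different $N_0$-orbits. Hence $N_0P_S\ne P$, which proves (1).

**Step 4: returning to $U$.** Consider pairs $(B',\gamma)$, where $B'$ is an $H$-translate of $B$ and $\gamma$ is a colouring of $B'$. Call an $N$-orbit of such pairs a *type*. The group $Q\cong H/N$ acts on the types. Let $\tau(B')$ be the type of $(B',c|B')$. These random types are independent.

The law of $\tau(B)$ is $Q$-invariant, because $\varphi(H_B)=Q$. If $\tau(B)$ is fixed by $Q$, then the stabiliser of $(B,c|B)$ in $H$ maps onto $Q$, and so $\psi(P_{\bar c})=Q$. By (1), $\tau(B)$ is fixed by $Q$ with probability at most $1-\varepsilon$.

If $\varphi(H_c)=Q$, then the formal sum $\sum_{B'}\tau(B')$ is $Q$-invariant. Condition on the colours outside $B$. This determines $\sigma=\sum_{B'\ne B}\tau(B')$, and there are two cases.

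If $\sigma$ is invariant, then $\sigma+\tau(B)$ is invariant only when $\tau(B)$ is fixed by $Q$. This has probability at most $1-\varepsilon$.

If $\sigma$ is not invariant, then any type $\tau$ making $\sigma+\tau$ invariant is not fixed by $Q$. There is at most one such type, since invariance of $\tau-\tau'$ with $\tau\ne\tau'$ would force $\tau$ to be fixed. By invariance of the law of $\tau(B)$, this type has probability at most $\frac12\le1-\varepsilon$. ∎

## 4. Soluble groups

On a finite set, let $\pi_t$ be the law of the random subset containing each element independently with probability $t$. A random subset $\Sigma$ is *dominated* by $\pi_t$ if $\mathbb P(\Sigma\in\mathcal U)\le\pi_t(\mathcal U)$ for every family $\mathcal U$ closed under supersets. By Strassen's theorem [14], this holds if and only if $\Sigma$ can be coupled to lie inside a subset with law $\pi_t$.

**Lemma 3.** *For each $\eta\in(0,\frac12]$ there is $b=b(p,\eta)$ with the following property. Every soluble transitive group $H$ on a finite set $U$ has block systems $\mathcal Z$ and $\mathcal Y$ such that $\mathcal Z$ refines $\mathcal Y$, the blocks of $\mathcal Z$ have size at most $b$, and*
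$$\Sigma(c)=\{Y\in\mathcal Y: H_c\text{ moves some block of }\mathcal Z\text{ contained in }Y\}$$
*is dominated by $\pi_\eta$.*

*Proof.* Put $\theta=\eta/2$, and choose $\alpha>0$ with $3\alpha^{1/4}\le\theta^2$. By (W2), choose $a\ge2$ such that the weight of a set of at least $a$ points takes each value with probability at most $\alpha$. By (F1), choose $n_1\ge 4$ such that $|P|\rho^{n/4}\le\theta$ for all soluble primitive groups $P$ of degree $n>n_1$. Put $b=an_1$.

If $|U|\le b$, take $\mathcal Z=\mathcal Y=\{U\}$. Otherwise take a maximal chain of block systems $\mathcal B_0,\dots,\mathcal B_\ell$, from the singletons to $\{U\}$. The *children* of $B\in\mathcal B_i$ are the members of $\mathcal B_{i-1}$ inside it, and $H_B$ permutes them primitively. Call $B$ *active* if some element of $H_B$ preserves $c|B$ and moves a child of $B$. This event depends only on $c|B$.

Let $j\geq 1$ be least such that the blocks of $\mathcal B_j$ have size at least $a$, and put $\mathcal Y=\mathcal B_j$. If these blocks have size at most $b$, put $\mathcal Z=\mathcal Y$. Otherwise put $\mathcal Z=\mathcal B_{j-1}$. In the latter case each $Y\in\mathcal Y$ has more than $n_1$ children. By (F3), and (W3) applied to the parities of their weights, $Y$ is then active with probability at most $\theta$.

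For $B\in\mathcal B_i$ with $i\ge j$, let $\mathcal Y_B$ be the set of members of $\mathcal Y$ inside $B$, and put $m_i=|\mathcal Y_B|$. Let $i>j$. By (F3), an element of $H_B$ that moves a child moves at least half of $\mathcal Y_B$. Applying (F2) to the group induced on $\mathcal Y_B$, and (W3) to the weights, gives
$$\mathbb P(B\text{ is active})\le3^{m_i}\alpha^{m_i/4}\le\theta^{2m_i}. \tag{2}$$

Define $\Sigma_B\subseteq\mathcal Y_B$ recursively. For $Y\in\mathcal Y$, put $\Sigma_Y=\{Y\}$ if $\mathcal Z\ne\mathcal Y$ and $Y$ is active, and $\Sigma_Y=\emptyset$ otherwise. For a larger block $B$, put $\Sigma_B=\mathcal Y_B$ if $B$ is active. If it is not, let $\Sigma_B$ be the union of the sets $\Sigma_{B'}$ over its children $B'$. An element of $H_c$ that fixes an inactive block fixes each of its children. Descending from $U$, we obtain $\Sigma(c)\subseteq\Sigma_U$.

Put $t_j=\theta$ and $t_i=t_{i-1}+\theta^{m_i}$ for $i>j$. These exponents $m_i$ are distinct and at least $2$, so $t_i\le2\theta=\eta$. It suffices to show by induction that $\Sigma_B$ is dominated by $\pi_{t_i}$ for $B\in\mathcal B_i$. We have already seen this for $i=j$.

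Let $i>j$. Let $\mathcal U$ be a family of subsets of $\mathcal Y_B$ that is closed under supersets and is neither empty nor the whole power set. Put $f(t)=\pi_t(\mathcal U)$. Differentiation gives the Margulis–Russo formula
$$f'(t)=\sum_{(S,Y)}t^{|S|}(1-t)^{m_i-1-|S|},$$
where the sum is over pairs with $S\notin\mathcal U$ and $S\cup\{Y\}\in\mathcal U$. There is at least one such pair, so $f'(t)\ge\theta^{m_i}$ on $[\theta,\frac12]$.

The sets $\Sigma_{B'}$ of the children are independent, so by induction their union is dominated by $\pi_{t_{i-1}}$. By (2),
$$\mathbb P(\Sigma_B\in\mathcal U)\le f(t_{i-1})+\theta^{2m_i}\le f(t_i).$$
This completes the induction. ∎

The next proof uses complementary random supports to force commutation. A similar idea appears for quantum codes in [11].

**Proposition 4.** *There is $d=d(p)$ such that the following hold for every soluble permutation group $H$ on a finite set $U$.*

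*(a) For $x\in U$ and $\eta\in(0,\frac12]$, we have $\mathbb P(|H_cx|>b(p,\eta))\le\eta$.*

*(b) If $\varphi\colon H\to Q$ is an epimorphism and $Q^{(d)}\ne1$, then $\mathbb P(\varphi(H_c)=Q)\le\frac12$.*

*Proof.* For (a), apply Lemma 3 to the orbit of $x$. With probability at least $1-\eta$, the group $H_c$ fixes the block of $\mathcal Z$ containing $x$.

For (b), put $b=b(p,\frac12)$ and $d=b!+1$. Apply Lemma 3 with $\eta=\frac12$ to each orbit. A subset with law $\pi_{1/2}$ has the same law as its complement. So on each orbit we can couple two $p$-random colourings $c,c'$ with $\Sigma(c)\cap\Sigma(c')=\emptyset$. Do this independently on the different orbits.

Let $K\trianglelefteq H$ consist of the elements fixing every block of all the systems $\mathcal Z$. Elements of $H_c$ and of $H_{c'}$ move disjoint sets of these blocks, so $[H_c,H_{c'}]\le K$. The group $K$ is soluble with orbits of size at most $b$, so $K^{(b!)}=1$.

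If the probability in (b) exceeded $\frac12$, some outcome would satisfy $\varphi(H_c)=\varphi(H_{c'})=Q$. Then $[Q,Q]\le\varphi(K)$, and so $Q^{(d)}=1$. ∎

## 5. Proof of Theorem A

Let $d=d(p)$ be as in Proposition 4.

### 5.1. Part (a) for compact groups

Let $L\le\operatorname{Sym}(X)$ be compact with infinite motion. In this subsection, "invariant" means $L$-invariant.

Let $F$ be a finite invariant set, and let $U$ range over the finite invariant subsets of $X\setminus F$. By infinite motion, the compact sets $L_{(U)}\setminus L_{(F)}$ have empty intersection. They form a family closed under finite intersections, so one of them is empty.

Apply this repeatedly, with $F$ containing the first $i$ points of $X$ and all sets chosen earlier. We obtain pairwise disjoint finite invariant sets $U_1,U_2,\dots$ such that
$$\text{for every finite }F\subseteq X,\quad L_{(U_i)}\le L_{(F)}\ \text{ for all large }i. \tag{3}$$

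For $J\le L$, a *section of $J$* will mean a section of $J|F$ for some finite invariant $F$. For $I\subseteq\mathbb N$, let $J_I$ be the stabiliser in $J$ of the restriction of $c$ to $\bigcup_{i\in I}U_i$.

**Lemma 5.** *Let $J\le L$ be closed, let $I$ be infinite, and let $Q$ be a finite group. Suppose there is $\delta>0$ such that $\mathbb P(\varphi(H_c)=Q)\le1-\delta$ for all $i$, all $H\le J|U_i$ and all epimorphisms $\varphi\colon H\to Q$. Then almost surely $Q$ is not a section of $J_I$.*

*Proof.* Fix a finite invariant set $F$, a subgroup $R\le J|F$ and an epimorphism $R\to Q$. There are countably many such choices, so it suffices to show that $\mathbb P(R\le J_I|F)=0$.

Let $\tilde R$ be the preimage of $R$ in $J$, and put $H_i=\tilde R|U_i$. By (3), for large $i$ the map $\tilde R\to Q$ factors through an epimorphism $\varphi_i\colon H_i\to Q$. If $R\le J_I|F$, then $\varphi_i((H_i)_{c|U_i})=Q$ for all large $i\in I$. These events are independent, and each has probability at most $1-\delta$. ∎

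Partition $\mathbb N$ into infinite sets $I_0,\dots,I_{k_0+1}$. Put $J_0=L_{I_0}$ and $J_r=(J_{r-1})_{I_r}$. The colours used in round $r$ are independent of $J_{r-1}$, so Lemma 5 applies conditionally on the earlier rounds. There are only countably many finite groups up to isomorphism, so almost surely all of the following hold.

1. $J_0$ has no monolithic section of order greater than $k_0$. This uses Proposition 2 with its first hypothesis.
2. For $1\le r\le k_0$, the group $J_r$ has no monolithic section of order greater than $k_0-r$. This follows by induction from Proposition 2 with its second hypothesis. In particular, all sections of $J_{k_0}$ are soluble.
3. All sections of $J_{k_0+1}$ have derived length at most $d$, by Proposition 4(b).

Since $L_c\le J_{k_0+1}$, we conclude that $(L_c)^{(d)}=1$ almost surely.

For a finite invariant set $F$, let $L[F]$ be the stabiliser in $L$ of $c|(X\setminus F)$. The action of $L$ on $X\setminus F$ is faithful, and its image is compact with infinite motion. Hence
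$$L[F]\text{ is independent of }c|F,\quad\text{and}\quad L[F]^{(d)}=1\text{ almost surely}. \tag{4}$$

### 5.2. Part (a) in general

We use the decomposition from [9]. Let $V\le G$ be a compact pointwise stabiliser of a finite set, with orbits $S_1,S_2,\dots$. Put
$$G_n=\{g\in G: gS_i=S_i\text{ for all }i\ge n\},\qquad G_\infty=\bigcup_nG_n.$$
The groups $G_n$ increase and contain $V$. Each is closed with finite orbits, and hence compact. The set $G\setminus G_\infty$ is a countable union of cosets $gV$.

Fix such a coset. All its elements map $S_i$ to $gS_i$, and $gS_i\ne S_i$ for infinitely many $i$. Each point lies in at most two of the finite sets $S_i\cup gS_i$. So we can select infinitely many of these indices for which the sets $S_i\cup gS_i$ are pairwise disjoint. By (W1) and independence, almost surely $w(S_i)\ne w(gS_i)$ for some $i$, and then no element of $gV$ preserves $c$. Thus
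$$G_c=\bigcup_n(G_n)_c\quad\text{almost surely}. \tag{5}$$
The union is increasing, so $(G_c)^{(d)}=1$ almost surely by Section 5.1.

For compactness, fix $x\in X$ and $\eta\in(0,\frac12]$. Given $n$, put $O=G_nx$ and condition on the colours outside $O$. By (4), Proposition 4(a) applies to $G_n[O]|O$. It gives
$$\mathbb P\bigl(|(G_n)_c\,x|>b(p,\eta)\bigr)\le\eta .$$
Let $n\to\infty$ and then $\eta\to0$. By (5), the orbit $G_cx$ is almost surely finite. Since $X$ is countable and $G_c$ is closed, $G_c$ is almost surely compact. ∎

### 5.3. Part (b)

First let $L\ne1$ be compact with infinite motion. Split the sets $U_i$ of (3) into $d+1$ infinite families, with unions $X_0,\dots,X_d$. By (3), $L$ acts faithfully and with infinite motion on each $X_j$. By part (a), some colouring of $X_0$ has a stabiliser $L_0$ of derived length at most $d$.

We now reduce the derived length, as in [3]. Suppose that the stabiliser $L_{j-1}$ obtained so far is nontrivial, and let $A$ be the last nontrivial term of its derived series. Give colour $1$ to exactly one point of each $A$-orbit on $X_j$. Since $A$ is abelian, an element of $A$ preserving this colouring fixes $X_j$ pointwise, and so is trivial. The new stabiliser $L_j\le L_{j-1}$ therefore meets $A$ trivially and has smaller derived length. After at most $d$ steps the stabiliser is trivial.

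By discarding finitely many $U_i$, we can leave any given finite set unused. So the $L$-asymmetric colourings are dense. For a compact set $C$ of permutations, the colourings preserved by some element of $C$ form a closed set. Taking $C=L\setminus L_x$ for each $x\in X$ shows that the $L$-asymmetric colourings form a dense $G_\delta$ set.

Apply this to each $G_n$. For each coset $gV$ outside $G_\infty$, the colourings preserved by some element of $gV$ form a closed set. It is null by Section 5.2, and hence nowhere dense. So the $G$-asymmetric colourings are comeagre, and by Baire's theorem they exist. ∎

## 6. Almost sure asymmetry

Put $s=p^2+q^2$. Throughout this section we assume $s\le2^{-1/2}$.

### 6.1. A branching lemma

Let $A$ be an abelian group acting on a finite set that carries the $p$-random colouring $c$. A *search tree of depth $k$* is a finite rooted tree with all leaves at depth $k$, together with the following deterministic data.

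- Each non-leaf node $v$ has an $A$-orbit $O_v$, and a coset $C_v$ of a subgroup of $A|O_v$ with $1\notin C_v$.
- The edges from $v$ to its children are labelled bijectively by the elements of $C_v$.
- The orbits along any path from the root are distinct. Different branches may use the same orbit.

An edge labelled $\gamma\in C_v$ is *open* if $\gamma$ preserves $c|O_v$. The tree *survives* if it has an open path from the root to a leaf. Let $u_k$ be the supremum of the survival probability over all such actions and all search trees of depth $k$. Truncation shows that $u_k$ is non-increasing.

**Lemma 6.** *$u_k\to0$ as $k\to\infty$.*

*Proof.* Let $m_v$ be the expected number of open edges from $v$ to its children, and put $n=|O_v|$. The group $A|O_v$ is regular of order $n$, so $|C_v|$ is a proper divisor of $n$. An element of order $r\ge2$ preserves $c|O_v$ with probability
$$(p^r+q^r)^{n/r}\le s^{n/2}\le2^{-n/4}.$$
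Hence $m_v\le|C_v|\,2^{-n/4}$.

Call $v$ *small* if $n\le8$ and $|C_v|\ge2$. If $v$ is not small, then
$$m_v\le\max\{2^{-1/2},\ \tfrac92\cdot2^{-9/4}\}<0.95 .$$
If $v$ is small, then $(n,|C_v|)$ is one of $(4,2)$, $(6,2)$, $(6,3)$, $(8,2)$, $(8,4)$. Our bound gives $m_v\le1$ in every case except $(6,3)$. In that case $C_v$ consists of one involution and two elements of order $6$, so
$$m_v=s^3+2(p^6+q^6)=\tfrac32s(s^2+2s-1)\le\tfrac32-\tfrac{3}{4\sqrt2}<1 .$$
Thus $m_v\le1$ for every non-leaf node.

Let $R_v$ be the event that the path from the root to $v$ is open. Let $E_v$ be the event that the subtree rooted at $v$ survives. These two events are independent. Let $M_i$ be the sum of $\mathbb P(R_v)$ over the nodes $v$ at depth $i$. Then $M_0=1$ and
$$M_{i+1}=\sum_{v\text{ at depth }i}\mathbb P(R_v)\,m_v\le M_i .$$

Suppose that $u=\lim u_k>0$, and fix $j$ with $2^ju\ge2$. Consider any search tree of depth $j+k$.

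*Case 1: some node at depth less than $j$ is not small.* Take such a node $v$ of least depth. The orbits of its ancestors contain at most $8j$ points, so $\mathbb P(R_v)\ge2^{-8j}$. Hence $M_j\le1-0.05\cdot2^{-8j}$. The survival probability is at most
$$M_ju_k\le u_k-0.05\cdot2^{-8j}u .$$

*Case 2: all nodes at depth less than $j$ are small.* Then there are at least $2^j$ nodes at depth $j$. The orbits used at smaller depths contain at most $8\cdot4^j$ points in total. Let $D$ be the event that all these points receive a fixed colour of probability $\rho$. Put $\delta=\mathbb P(D)$, so that $\delta\ge2^{-8\cdot4^j}$.

For $v$ at depth $j$ we have $D\subseteq R_v$. Also $\mathbb P(E_v\mid D)\ge\mathbb P(E_v)$, because making entire orbits monochromatic cannot close an edge. With sums over the nodes at depth $j$, the survival probability is therefore at most
$$
\begin{aligned}
\delta+\sum_v\mathbb P\bigl((R_v\cap E_v)\setminus D\bigr)
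&\le\delta+\sum_v\bigl(\mathbb P(R_v)-\delta\bigr)\mathbb P(E_v)\\
&\le\delta+(1-2^j\delta)\,u_k\\
&\le u_k-\delta .
\end{aligned}
$$

Together, the two cases give $u_{j+k}\le u_k-\kappa$ for some $\kappa>0$ independent of $k$. Letting $k\to\infty$ gives a contradiction. ∎

### 6.2. Theorem B: (i) implies (ii)

Let $G$ be $2$-closed and locally compact, with infinite motion. We use $2$-closure only through the following lemma.

**Lemma 7.** *Let $\tau$ be a non-identity permutation of a finite set $W\subseteq X$. Then some point $x\notin W$ is moved by every element of $G$ that extends $\tau$.*

*Proof.* We may assume that some element of $G$ extends $\tau$. Let $\hat\tau$ be the extension of $\tau$ by the identity. By infinite motion, $\hat\tau\notin G$. So $\hat\tau$ maps some ordered pair out of its $G$-orbit.

This pair cannot lie within $W$, nor within $X\setminus W$. It therefore consists of a point of $W$ and a point $x\notin W$. An element of $G$ extending $\tau$ and fixing $x$ would agree with $\hat\tau$ on the pair, which is impossible. ∎

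By (5), it suffices to prove that $L_c=1$ almost surely for each compact $L\le G$. Let $e$ be the least non-negative integer such that
$$L[F]^{(e)}=1\text{ almost surely, for every finite }L\text{-invariant }F .$$
It exists by (4). If $e=0$, we are done by taking $F=\emptyset$. Suppose that $e\ge1$.

Fix finite $L$-invariant sets $F\subseteq W_0$ and a non-identity permutation $\sigma$ of $W_0$. Let $\mathcal E$ be the event that some element of $L[F]^{(e-1)}$ extends $\sigma$. We shall show that $\mathbb P(\mathcal E)=0$. There are countably many choices of $W_0$ and $\sigma$, so this gives $L[F]^{(e-1)}=1$ almost surely for every $F$. That contradicts the minimality of $e$.

Choose finite $L$-invariant sets $W_0\subseteq W_1\subseteq\cdots$ as follows. For every $W\subseteq W_i$ and every non-identity permutation $\tau$ of $W$, include in $W_{i+1}$ a point $x(W,\tau)$ given by Lemma 7. These choices do not depend on $c$.

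Fix $k$, and condition on the colours outside $W_k$. This determines the group
$$A=L[W_k]^{(e-1)},$$
which is almost surely abelian. It contains $L[F]^{(e-1)}$, whatever the colours on $W_k$ are. Those colours are still $p$-random.

If no element of $A$ extends $\sigma$, then $\mathcal E$ fails. Otherwise we build a search tree of depth $k$ for the action of $A$ on $W_k$.

A node at depth $i$ carries a pair $(W,\tau)$. Here $W$ is $A$-invariant with $W_0\subseteq W\subseteq W_i$, and $\tau\in A|W$ extends $\sigma$. The root carries $(W_0,\sigma)$. For a node $v$ at depth $i<k$ carrying $(W,\tau)$, put
$$O_v=A\,x(W,\tau),\qquad C_v=\{g|O_v: g\in A,\ g|W=\tau\}.$$
Then $O_v\subseteq W_{i+1}\setminus W$. The set $C_v$ is a coset of $A_{(W)}|O_v$, and $1\notin C_v$ by Lemma 7. The child labelled $\gamma\in C_v$ carries $(W\cup O_v,\tau\cup\gamma)$.

An element $g$ witnessing $\mathcal E$ lies in $A$, so its restrictions determine a path from the root to a leaf. The orbits on this path avoid $F$, so $g$ preserves their colours and the path is open. Hence $\mathbb P(\mathcal E)\le u_k$ for every $k$. By Lemma 6, $\mathbb P(\mathcal E)=0$. ∎

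### 6.3. Theorem B: (ii) implies (iii)

This implication holds for every $p$. Consider a countable locally finite graph with infinite motion. No automorphism moves a vertex of a finite component, since otherwise there would be a non-identity automorphism with finite support. By (ii), the colouring of each infinite component is almost surely asymmetric.

Let $v$ and $v'$ lie in different infinite components. If a colour-preserving automorphism maps $v$ to $v'$, then for every $r$ the spheres of radius $r$ about $v$ and $v'$ have equal weight. By (W1) and independence, this has probability zero. There are only countably many pairs $v,v'$. ∎

## 7. Sharpness

### 7.1. Theorem B: (iii) implies (i)

We use a variant of the Cai–Fürer–Immerman construction [4]. Let $T$ be the $3$-regular tree, with an arbitrary root, and let $E(v)$ be the set of edges at $v$. Put
$$\Phi_v=\Bigl\{(v,a): a\in\mathbb F_2^{E(v)},\ \sum_{e\in E(v)}a_e=0\Bigr\}.$$
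Each $\Phi_v$ has four elements. Define a graph $\Gamma$ on $\bigcup_v\Phi_v$ by joining $(v,a)$ to $(v',a')$ when $e=vv'$ is an edge of $T$ and $a_e=a'_e$.

The graph $\Gamma$ is $6$-regular. Any two members of $\Phi_v$ agree in some coordinate and so have a common neighbour. It follows that $\Gamma$ is connected.

Call $z\in\mathbb F_2^{E(T)}$ *even* if $\sum_{e\in E(v)}z_e=0$ for all $v$. Each even $z$ gives an automorphism $(v,a)\mapsto(v,a+z|E(v))$. These automorphisms, together with $\operatorname{Aut}(T)$, generate a vertex-transitive group.

*The graph $\Gamma$ has infinite motion.* Suppose that a non-identity automorphism has finite support. Choose a moved vertex $(v,a)$ with $v$ farthest from the root, and let $v_1,v_2$ be children of $v$. The sets $\Phi_{v_1}$ and $\Phi_{v_2}$ are fixed pointwise, so $(v,a)$ and its image have the same neighbours in them. The image therefore lies in $\Phi_v$ and agrees with $a$ in two coordinates. So it equals $(v,a)$, a contradiction.

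Now suppose that $s>2^{-1/2}$. Call a pair of distinct edges $e,f\in E(v)$ an *open turn* if flipping the coordinates $e$ and $f$ preserves the colouring of $\Phi_v$. This flip is a product of two disjoint transpositions, so each turn is open with probability $s^2$. Turns at different vertices of $T$ are independent.

The paths that start with a given edge and descend through open turns form a Galton–Watson tree with mean offspring number $2s^2>1$. This tree is infinite with some probability $\zeta>0$.

For a non-root vertex $v$, consider the subtree formed by $v$ and its descendants. With probability at least $s^2\zeta^2$, it contains a double ray all of whose turns are open. There are infinitely many disjoint subtrees of this form, so almost surely such a double ray exists. The indicator of its edge set is even, and it gives a non-identity automorphism preserving $c$. This completes the proof of Theorem B. ∎

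### 7.2. Groups that are not 2-closed

Both of the following examples work for every $p\in(0,1)$.

**The stabiliser can be almost surely infinite.** Let $T$ be the $4$-regular tree and let $X=E(T)\times\mathbb F_2$. Let the group of even vectors $z$ act by $(e,i)\mapsto(e,i+z_e)$. This group is compact. It has infinite motion, because every finite forest with an edge has a leaf.

Each fibre $\{e\}\times\mathbb F_2$ is monochromatic independently with probability $s\ge\frac12$. Since $3s>1$, the Galton–Watson argument above almost surely gives infinitely many double rays of such edges. Each yields an element of the stabiliser. So $2$-closure cannot be dropped from Theorem B, even for $p=\frac12$.

**The stabiliser need not be nilpotent.** Let $T$ be a rooted tree in which each vertex at depth $i$ has $n_i\ge1$ children, and let $X=V(T)\times\mathbb F_3$. Let $G$ consist of the maps
$$(v,x)\mapsto(v,\lambda x+a_v),\qquad\text{where }\lambda=\pm1\text{ and }a_v=\sum_{v'\text{ child of }v}a_{v'}\text{ for all }v.$$
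This group is compact. It has infinite motion: an element with $\lambda=-1$ moves points in every fibre, and if $a_v\neq0$ then $a$ is nonzero along a ray.

Let $n_i$ grow sufficiently fast. Then, with positive probability, the root fibre is monochromatic and every vertex has a child with a monochromatic fibre. Suppose that this event occurs.

Every $2$-colouring of $\mathbb F_3$ is preserved by the identity and by some map $x\mapsto-x+a$. So any choice of $\lambda$ and $a_{\mathrm{root}}$ extends, level by level, to an element of $G_c$: at each vertex, use one monochromatic child to correct the sum. Thus $G_c$ maps onto $S_3$ with positive probability.

## References

1. L. Babai, On the order of uniprimitive permutation groups, *Ann. of Math.* 113 (1981), 553–568.
2. L. Babai, On the order of doubly transitive permutation groups, *Invent. Math.* 65 (1982), 473–484.
3. L. Babai, Asymmetric coloring of locally finite graphs and profinite permutation groups: Tucker's Conjecture confirmed, *J. Algebra* 607 (2022), 64–106.
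4. J.-Y. Cai, M. Fürer and N. Immerman, An optimal lower bound on the number of variables for graph identification, *Combinatorica* 12 (1992), 389–410.
5. J. D. Dixon, The Fitting subgroup of a linear solvable group, *J. Austral. Math. Soc.* 7 (1967), 417–424.
6. J. D. Dixon and B. Mortimer, *Permutation Groups*, Springer, 1996.
7. W. Imrich, S. M. Smith, T. W. Tucker and M. E. Watkins, Infinite motion and 2-distinguishability of graphs and groups, *J. Algebraic Combin.* 41 (2015), 109–122.
8. F. Lehner, Random colourings and automorphism breaking in locally finite graphs, *Combin. Probab. Comput.* 22 (2013), 885–909.
9. F. Lehner, Asymmetric colouring of locally compact permutation groups, arXiv:2208.08844.
10. H. Lei, Y. Wang and Y. Zhao, Colorings breaking prescribed families of graph automorphisms, arXiv:2611.02762.
11. F. Pastawski and B. Yoshida, Fault-tolerant logical gates in quantum error-correcting codes, *Phys. Rev. A* 91 (2015), 012305.
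12. L. Pyber, On the orders of doubly transitive permutation groups, elementary estimates, *J. Combin. Theory Ser. A* 62 (1993), 361–366.
13. L. Sabatini, On stabilizers in finite permutation groups, arXiv:2411.18534.
14. V. Strassen, The existence of probability measures with given marginals, *Ann. Math. Statist.* 36 (1965), 423–439.
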